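# Explicit asymptotic expansions for all irreducible characters of tame $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a tamely ramified reductive group over a non-Archimedean local field of any characteristic, whose residual characteristic is odd and prime to the order of the Weyl group. We express the character of an arbitrary irreducible smooth representation of $G$, on the whole regular set, through the local character expansions of a depth-zero representation of a twisted Levi subgroup. The correction factor is the character of a $p$-adic Weil representation. Formulæ of this kind were known for supercuspidal representations. We also prove the Hales–Moy–Prasad conjecture under the same hypothesis.

## 1. Introduction

### 1.1. Motivation

Much of what is known about supercuspidal L-packets has been read off from character formulæ. The most general of these go back to Spice [S1], building on [AS]. The main result [S1, Theorem 5.3.11] concerns a supercuspidal representation $\pi$ of depth $r>0$ coming from Yu's construction [Y], and a compact semisimple element $\gamma$. On the depth-$r$ neighbourhood of $\gamma$, it converts an asymptotic expansion for a representation $\pi'$ of a twisted Levi subgroup $G'$ into one for $\pi$. The sequel [S2] carries the induction down to depth zero, and [FKS, FK] give closed formulæ for non-singular supercuspidals. The arguments of [S1, S2] use the homogeneity theorems of [D, KM1], and inherit their restrictions on the field.

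Less is known for other representations. Kim and Murnaghan [KM1, KM2] obtain expansions near the identity when $p$ is large (see also [CK] for $\mathrm{GL}_n$). They are recentred in [S1, Theorem 4.4.11], but without a computation of the coefficients. The obstacle, as noted in [S2, §1.1], was the lack of a general matching between $G$ and $G'$. Every block has since been reduced to depth zero [AFMO, DF]; but, as far as we know, the effect of such a reduction on characters has not been determined.

We attach a representation $\pi'$ to *every* irreducible $\pi$ of depth $r>0$, and prove in Theorem 5.4.1 that
$$\Theta_{\pi,\gamma}=\sum_{g}\tau(g^{-1}\gamma g)\,\operatorname{Ind}\bigl(\Theta_{{}^g\pi',\gamma}\bigr).$$
Here $\Theta_{\pi,\gamma}$ is the character near $\gamma$, viewed on the Lie algebra of the centraliser; $\tau$ is the character of the Weil representation of $\mathfrak g/\mathfrak g'$; and $\operatorname{Ind}$ takes Fourier transforms of orbital integrals to Fourier transforms of orbital integrals. This improves on [S1, Theorem 5.3.11] as follows.

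- The representation need not be supercuspidal, and $\gamma$ need not be compact.
- The formula holds at every depth $t\le r$ beyond the singular depth of $\gamma$. For topologically semisimple $\gamma$, it holds on all topologically nilpotent elements.
- The only assumption is Hypothesis 2.1.1, under which Yu's construction is known to be exhaustive [F2]. The field may have positive characteristic, or be arbitrarily ramified.

Theorem 5.4.3 iterates the formula down to depth zero. As in [S2], the depth-zero coefficients remain as input. We prove nothing when $p$ divides the order of the Weyl group.

### 1.2. Structure of the paper

In §2, we fix notation. In §3, we construct a mock exponential map, following [A] and [BKV, Appendix C], and recall the theory of good elements.

In §4, we prove the homogeneity results that we need. The method is the "descent and recovery" of Waldspurger [W] and DeBacker [D], with associated cocharacters in place of $\mathfrak{sl}_2$-triples and a scaling argument in place of the classification of nilpotent orbits. The graded slices that we use also appear in [CO, Ts]. One consequence, Theorem 4.2.2, was known for large $p$ [D, AK].

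In §5, we construct $\pi'$ and compare characters. The construction is a one-step variant of the coefficient-system method of Dat and Fintzen [DF], although we have not compared the two correspondences. Fintzen and Kaletha [FK] have already used the $p$-adic symplectic space $\mathfrak g/\mathfrak g'$ to explain the roots of unity in supercuspidal characters. The vanishing of integrals over shells in §5.3 is an idea from [AS, S1].

## 2. Notation and definitions

### 2.1. Groups and filtrations

Let $F$ be a non-Archimedean local field with $\operatorname{ord}(F^\times)=\mathbb Z$, maximal ideal $\mathfrak p$, and residue field $\mathfrak f$ of characteristic $p$. Fix a character $\psi$ of $F$ that is trivial on $\mathfrak p$ but not on the integers. We use the same letter for an algebraic group and its group of $F$-points, and write $\mathsf Z(\cdot)$ for centres.

**Hypothesis 2.1.1.** The group $G$ is connected, reductive, and split over a tame extension. The prime $p$ is odd, and does not divide the order of the absolute Weyl group of $G$.

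All maximal tori are then tame [F1]. A *full-rank subgroup* is a connected, reductive subgroup containing a maximal torus. Such subgroups inherit the hypothesis, so everything that we say about $G$ applies to them.

For $y$ in the building $\mathcal B(G)$, we have the Moy–Prasad filtrations $G_{y,a}$ and $\mathfrak g_{y,a}$. Their unions over $y$ are $G_a$ and $\mathfrak g_a$. For a subspace $V\subseteq\mathfrak g$, put $V_{y,a}=V\cap\mathfrak g_{y,a}$. When $y$ is understood, $O(a)$ denotes an element of $\mathfrak g_{y,a}$. We use the following standard facts [MP, AD, AR], in which $L$ is a full-rank subgroup.

**(B1)** There is an invariant, symmetric form $B$ on $\mathfrak g$ for which $\mathfrak g_{y,a}$ and $\mathfrak g_{y,(-a)+}$ are dual under $\psi\circ B$. We put $\psi_X=\psi(B(X,\cdot))$.

**(B2)** Each $y\in\mathcal B(L)$ lies in $\mathcal B(T)$ for some maximal torus $T\subseteq L$. The filtrations at $y$ may be computed root by root over a splitting field of $T$.

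**(B3)** The isogenies $\mathsf Z(L)^\circ\times L_{\rm sc}\to L$ and $L_{\rm sc}\to L_{\rm ad}$ have degree prime to $p$. They identify the filtered Lie algebras and the positive-depth filtration subgroups.

**(B4)** The set $\mathfrak g_a$ is open and closed, and is defined by the valuations of the eigenvalues of the semisimple part. In particular, $\mathfrak l\cap\mathfrak g_a=\mathfrak l_a$, and $\mathfrak g_a$ jumps only at a discrete set of $a$.

**(B5)** A coset $X+\mathfrak g_{y,a+}\subseteq\mathfrak g_{y,a}$ either misses $\mathfrak g_{a+}$, or lies in $\mathfrak g_{y_1,a+}$ for some $y_1$ arbitrarily close to $y$. In the second case it is called *degenerate*. Every non-nilpotent element lies in a non-degenerate coset.

### 2.2. Distributions

We write $e_{K,\chi}$ for the idempotent attached to a character $\chi$ of a compact, open subgroup $K$, and omit $\chi$ if it is trivial. The symbol $\operatorname{avg}$ denotes integration against normalised Haar measure.

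Symplectic spaces carry their self-dual measures. Accordingly, the orbit $\mathcal O$ of $X$ carries the Liouville measure $\mu_{\mathcal O}$ of the form $B(X,[\cdot,\cdot])$. There are finitely many nilpotent orbits, and their measures converge [Mc]. They therefore span the invariant distributions supported on the nilpotent cone.

For a distribution $\nu$ on $\mathfrak g$, put $\hat\nu(Y)=\int\psi_X(Y)\,d\nu(X)$, as a generalised function. If $D$ is a generalised function on $\mathfrak g_t$, $a\ge t$, and $X\in\mathfrak g_{y,-a}$, then we define its *component*
$$D_{y,a,X}(Y)=\operatorname*{avg}_{A\in\mathfrak g_{y,a}}D(Y+A)\,\psi_X(-A)\qquad(Y\in\mathfrak g_{y,t}).$$
We call the component degenerate if $X+\mathfrak g_{y,(-a)+}$ is. If $D=\hat\nu$ on $\mathfrak g_t$, then $D_{y,a,X}$ is the Fourier transform of the restriction of $\nu$ to that coset. An invariant $D$ always has this form with $\nu$ invariant, since we may extend it by zero.

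## 3. Compact, open subgroups

### 3.1. A mock exponential map

Everything below holds for any map with the properties in Lemma 3.1.1.

**Lemma 3.1.1.** *There is a $G$-equivariant bijection $\operatorname{Log}:G_{0+}\to\mathfrak g_{0+}$, with inverse $\operatorname{Exp}$, such that the following hold for all $y$, all $a,b>0$, and all $u\in G_{y,a}$ and $v\in G_{y,b}$.*

1. *If $L$ has full rank and $y\in\mathcal B(L)$, then $\operatorname{Log}$ maps $L_{y,a}$ onto $\mathfrak l_{y,a}$ and induces the Moy–Prasad isomorphism.*
2. *$\operatorname{Log}(uv)=\operatorname{Log}u+\operatorname{Log}v+\frac12[\operatorname{Log}u,\operatorname{Log}v]+O((a+b)+)$.*
3. *The operator $\operatorname{Ad}(u)-1-\operatorname{ad}(\operatorname{Log}u)$ raises depth by at least $2a$.*
4. *If $L$ is a twisted Levi subgroup, $y\in\mathcal B(L)$, $u\in L_{y,0+}$, and $w\in\mathfrak l^\perp_{y,b}$, then the $\mathfrak l$-component of $\operatorname{Log}(u\operatorname{Exp}w)$ is $\operatorname{Log}u+O(2b)$.*

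*Proof.* By (B3), we may treat tori and simply connected groups separately. Suppose that $G$ is a torus, split by a tame Galois extension $E$. Choose dual bases $(\chi_i)$ and $(\lambda_i)$ of its characters and cocharacters, and an integer $c\in E$ of trace $1$. Then we may take
$$\operatorname{Log}u=\operatorname{Tr}_{E/F}\Bigl(c\sum\tfrac12(\chi_i(u)-\chi_i(u)^{-1})\,d\lambda_i(1)\Bigr).$$

For each geometric simple factor of a simply connected group, we choose a representation $\varrho$. It is the standard representation plus its dual in type $A$, the sum of the three $8$-dimensional representations in type $D_4$, the standard representation in the other classical types, and the adjoint representation otherwise. It preserves a symmetric or alternating form, its class is stable under automorphisms, and its trace form is non-degenerate modulo $p$.

Let $\Pi:\operatorname{End}(\varrho)\to\mathfrak g$ be the orthogonal projection, and put $\operatorname{Log}u=\Pi(\varrho(u)-1)$. This map is defined over $F$. It is equivariant for automorphisms, so it sends $L$ into $\mathfrak g^{\mathsf Z(L)}=\mathfrak l$.

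The point $y$ filters $\operatorname{End}(\varrho)$ compatibly with $\Pi$. Writing $u$ as a product of torus and root elements gives $\varrho(u)=1+\operatorname{Log}u+O(2a)$, whence (3). The anticommutator of two elements of $\mathfrak g$ is self-adjoint, so is killed by $\Pi$, whence (2). Successive approximation then gives (1). For (4), note that $\varrho(u)w$ has no $\mathsf Z(L)^\circ$-invariant component.

Finally, the pre-image of $Y$ in $G_{y,0+}$ is a locally constant function of $y$ on the convex set where $Y\in\mathfrak g_{y,0+}$. Thus $\operatorname{Log}$ is injective on $G_{0+}$. ∎

By (2), $\operatorname{Log}$ takes cosets of $G_{y,b}$ in $G_{y,0+}$ to cosets of $\mathfrak g_{y,b}$, so it preserves normalised measures. For $X\in\mathfrak g_{y,-a}$, we also write $\psi_X$ for the character $\psi_X\circ\operatorname{Log}$ of $G_{y,a}$.

### 3.2. Good elements

Fix $r>0$, and put $s=r/2$. A semisimple element $Z$ of depth $-r$ is *good* if each of its root values is zero or has valuation $-r$. Given such an element, put
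$$G'=C_G(Z),\qquad W=\mathfrak g'^\perp,\qquad \mathcal U'=Z+\mathfrak g'_{(-r)+},\qquad \mathcal U=\operatorname{Ad}(G)\,\mathcal U'.$$
We write $Y=\operatorname{pr}Y+Y^W$ according to $\mathfrak g=\mathfrak g'\oplus W$. For a full-rank subgroup $L$ with $Z\in\mathfrak l$, put $L'=L\cap G'$ and $W_L=W\cap\mathfrak l$. The next two lemmas are essentially [KM1, §§2.3–2.4].

**Lemma 3.2.1.**

1. *If $\operatorname{Ad}(g)\mathcal U'$ meets $\mathcal U'$, then $g\in G'$.*
2. *If $X\in\mathcal U'\cap\mathfrak g_{y,-r}$, then $y\in\mathcal B(G')$, and $\operatorname{Ad}(G_{y,a})(X+\mathfrak g'_{y,a-r})=X+\mathfrak g_{y,a-r}$ for all $a>0$.*

*Proof.* For (1), conjugate the two semisimple parts by $G'$ into one Cartan subalgebra, over an algebraic closure. They then differ by a Weyl element that fixes the reduction of $Z$. Since $p$ is not a torsion prime, this element comes from $G'$, and the centralisers of the semisimple parts are connected, hence contained in $G'$.

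For (2), first suppose that $y\in\mathcal B(G')$. On the associated graded space of $W$, the operator $\operatorname{ad}X$ is the sum of the invertible operator $\operatorname{ad}Z$ and a commuting nilpotent one. Thus $\operatorname{ad}(X)W_{y,a}=W_{y,a-r}$, and successive approximation gives the equality.

In general, pass to a tame extension over which $G'$ is a Levi subgroup, and write $y=ny'$ with $y'\in\mathcal B(G')$ and $n$ in a corresponding unipotent radical. The $\mathfrak g'$-component $X$ of $\operatorname{Ad}(n^{-1})X$ lies in $\mathfrak g'_{y',-r}$. By the previous paragraph and induction on the height of roots, $n$ fixes $y'$. ∎

It follows that a coset of $\mathfrak g_{y,(-r)+}$ in $\mathfrak g_{y,-r}$ either lies in $\mathcal U$ or misses it. Hence $\mathcal U$ is open and closed, and is homeomorphic to $G\times_{G'}\mathcal U'$.

**Lemma 3.2.2.** *An irreducible representation $\pi$ of depth $r>0$ contains $(G_{x,r},\psi_Z)$ for some good $Z$ and some $x\in\mathcal B(G')$. If it also contains $(G_{y,a},\psi_X)$, then $X+\mathfrak g_{y,(-a)+}$ meets $\mathcal U$.*

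*Proof.* By [MP], $\pi$ contains some $(G_{y,r},\psi_X)$ with $X$ regular semisimple of depth $-r$. By [F1], $X$ lies in $\mathcal U'$ for some good $Z$. Lemma 3.2.1(2) and (B5) provide a point $x$ near $y$ with $\psi_X=\psi_Z$ on $G_{x,r}\subseteq G_{y,r}$.

For the second statement, irreducibility shows that, after conjugation, the two characters agree on the intersection of their domains. Dually, the two cosets meet. ∎

Fix a character $\phi$ of $G'$ that equals $\psi_Z$ on every $G'_{x,r}$. One exists, by extension from the torus $G'/G'_{\rm der}$. For $x\in\mathcal B(G')$, we have Yu's groups
$$J_x=\operatorname{Exp}(\mathfrak g'_{x,r}\oplus W_{x,s}),\qquad J_{x+}=\operatorname{Exp}(\mathfrak g'_{x,r}\oplus W_{x,s+}).$$
Let $e_x$ and $e'_x$ be the idempotents of $(J_{x+},\psi_Z\circ\operatorname{Log})$ and $(G'_{x,r},\phi)$, respectively. The coset dual to the first character is
$$Z+\mathfrak g'_{x,(-r)+}+W_{x,-s}=\operatorname{Ad}(G_{x,s})(Z+\mathfrak g'_{x,(-r)+}).$$
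By Lemma 3.2.1, its $G_{x,0+}$-conjugates partition $Z+\mathfrak g_{x,(-r)+}$. Hence
$$e_{G_{x,r},\psi_Z}=\sum_{k\in G_{x,0+}/G'_{x,0+}G_{x,s}}k\,e_x\,k^{-1}\tag{3.1}$$
is a sum of orthogonal idempotents. By the same lemma, and comparison of dual cosets,
$$e_y\,g\,e_x=0\quad\text{unless}\quad g\in J_yG'J_x.\tag{3.2}$$

### 3.3. Subgroups attached to a semisimple element

Let $\gamma\in G$ be semisimple, and put $H=C_G(\gamma)^\circ$. The *singular depth* $\operatorname{sd}(\gamma)$ is the maximum of $0$ and the numbers $\operatorname{ord}(\alpha(\gamma)-1)$, over the roots with $\alpha(\gamma)\ne1$. Given $y\in\mathcal B(H)$, choose a maximal torus $T\subseteq H$ with $y\in\mathcal B(T)$.

Let $M$, $N$, and $\bar N$ be the subgroups whose roots have $\operatorname{ord}\alpha(\gamma)$ zero, positive, and negative, respectively. For $i\ge0$, let $L^i$ (respectively, $L^{i+}$) be the full-rank subgroup of $M$ whose roots have $\operatorname{ord}(\alpha(\gamma)-1)\ge i$ (respectively, $>i$). These groups decrease from $L^0=M$ to $H$. By (B3), we may write
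$$\gamma=\gamma_0\gamma_+\quad\text{with }\gamma_0\in\mathsf Z(L^{0+}),\ \gamma_+\in T_{0+}\cap\mathsf Z(H),\tag{3.3}$$
and, for each $i>0$,
$$\gamma_+\in\mathsf Z(L^i)^\circ_{0+}\,\gamma_i\quad\text{with }\gamma_i\in T_i.\tag{3.4}$$
Then $\operatorname{sd}(\gamma_0)=0$ and $C_G(\gamma_0)^\circ=L^{0+}$.

We handle non-compact $\gamma$ by Casselman's argument [C]. Write $\pi_N$ for the unnormalised Jacquet module.

**Lemma 3.3.1.** *Let $\pi$ be admissible. Let $K=(K\cap\bar N)(K\cap M)(K\cap N)$ be a compact, open subgroup, and $\chi$ a character of $K$ that is trivial on the outer factors. Suppose that $m\in\gamma M_{y,0+}$ normalises $(K\cap M,\chi)$, that $m$ conjugates $K\cap N$ into itself, and that $m^{-1}$ conjugates $K\cap\bar N$ into itself. Then*
$$\operatorname{tr}(\pi(m)e_{K,\chi})=\operatorname{tr}(\pi_N(m)e_{K\cap M,\chi}).$$

*Proof.* Put $e=e_{K,\chi}$. By Jacquet's lemma, $e\pi$ surjects onto $e_{K\cap M,\chi}\pi_N$, and the surjection intertwines $eme$ with $m$. On its kernel, $(eme)^n=em^ne$ vanishes for large $n$, because $m$ contracts $N$. ∎

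## 4. Existence of asymptotic expansions

### 4.1. Homogeneity

In this subsection, $H$ is any group satisfying Hypothesis 2.1.1. For $y\in\mathcal B(H)$, put $V_c=\mathfrak h_{y,c}/\mathfrak h_{y,c+}$. Lemma 4.1.1 is our substitute for the Jacobson–Morozov theorem.

**Lemma 4.1.1.** *Let $\bar X\in V_c$ be degenerate. There is a rational cocharacter $\lambda$ of a maximal split torus whose apartment contains $y$, with integral weight spaces $V_b(j)$, such that $\bar X\in V_c(2)$ and $[\bar X,V_b(j)]=V_{b+c}(j+2)$ for all $b$ and all $j\ge-1$.*

*Proof.* Choose a uniformiser, and use it to form $\bar{\mathfrak h}=\bigoplus_{b\in\mathbb R/\mathbb Z}V_b$. By tame descent from a Chevalley basis, this is the Lie algebra of a reductive $\mathfrak f$-group $\bar H$ with the absolute root datum of $H$ (compare [RY, §4]). The grading comes from the action on $\bar H$ of a diagonalisable group scheme $\Delta$, and $(\bar H^\Delta)^\circ$ is the reductive quotient at $y$. The element $\bar X$ is nilpotent.

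We use the following facts, valid because $p$ is very good [J, §§2, 5; Mc].

- The orbit of $\bar X$ is separable.
- The cocharacters associated to $\bar X$ form a torsor under the unipotent radical $U$ of its centraliser.
- Each such cocharacter gives $\bar X$ weight $2$, has positive weights on $U$, and has non-negative weights on $\ker\operatorname{ad}\bar X$.

By duality, the image of $\operatorname{ad}\bar X$ contains all positive weight spaces. It therefore suffices to find an associated cocharacter that is defined over $\mathfrak f$ and fixed by $\Delta$. It will then lift, rationally, to a split torus of $H$.

Fix an associated cocharacter $\lambda_0$ over $\bar{\mathfrak f}$. The stabiliser of the line through $\bar X$ in $\operatorname{Aut}(\bar H_{\rm ad})$ is the semidirect product of $U$ with the centraliser of $\lambda_0$ in that stabiliser. It contains the image of $\Delta$. Over an algebraically closed field, any two sections of an extension of a diagonalisable group by a smooth unipotent group are conjugate [SGA3, XVII.5.1.1]. Thus $\Delta$ fixes some $U$-conjugate of $\lambda_0$.

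The $\Delta$-fixed associated cocharacters form a torsor under $U^\Delta$. This group is connected, because any of them contracts it. Lang's theorem now provides a rational point. ∎

We choose signs so that $V_b(j)$ has depth $b+j\epsilon$ at $y+\epsilon\lambda$. Proposition 4.1.2 is the uniqueness principle behind all our comparisons.

**Proposition 4.1.2.** *Let $t\le r$ be real numbers, and $D$ an invariant generalised function on $\mathfrak h_t$. Suppose that all components $D_{y,r,X}$ vanish, as do all non-degenerate components $D_{y,a,X}$ with $a>r$. Then $D=0$.*

*Proof.* Write $D=\hat\nu$ with $\nu$ invariant, and put $b=-t$. Call $(y,X)$ *bad* if $\nu(X+\mathfrak h_{y,b+})\ne0$. We must show that there are no bad pairs. In a bad pair, $X$ has depth less than $-r$ at $y$. Suppose that there is one, and let $c$ be the supremum of these depths.

The supremum is attained. Indeed, by invariance, we may choose bad pairs $(y_n,X_n)$ whose depths tend to $c$, with $y_n$ converging to a point $y$ of the reduced building. For large $n$, the coset $X_n+\mathfrak h_{y_n,b+}$ is a finite union of cosets of $\mathfrak h_{y,b+}$ inside $\mathfrak h_{y,c}$. One of these gives a bad pair $(y,X)$.

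Thus $c<-r\le b$, and the image $\bar X\in V_c$ is degenerate by hypothesis. Take $\lambda$ as in Lemma 4.1.1, and put $y_1=y+\epsilon\lambda$ with $\epsilon>0$ small. Then
$$\mathfrak h_{y_1,b+}/\mathfrak h_{y,b+}=\bigoplus_{j\ge1}V_b(j)\subseteq[\bar X,V_{b-c}].$$
Hence all cosets of $\mathfrak h_{y,b+}$ in $X+\mathfrak h_{y_1,b+}$ are conjugate under $H_{y,b-c}$, and $(y_1,X)$ is bad. But $X$ has depth greater than $c$ at $y_1$, a contradiction. ∎

Let $\mathcal E_t$ be the space of invariant generalised functions on $\mathfrak h_t$ whose non-degenerate components all vanish.

**Proposition 4.1.3.** *The space $\mathcal E_t$ is spanned by the $\hat\mu_{\mathcal O}$ with $\mathcal O$ nilpotent.*

*Proof.* Put $b=-t$. For $D=\hat\nu\in\mathcal E_t$ and $\bar X\in V_b$, write $\nu(\bar X)$ for the mass of the corresponding coset. By Proposition 4.1.2 with $r=t$, these numbers, as $y$ varies, determine $D$. There are finitely many such cosets up to conjugacy, so $\mathcal E_t$ is finite dimensional.

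We claim that $D=0$ if $D$ vanishes on $\mathfrak h_{t+}$. We have $\nu(\bar X)=0$ for non-nilpotent $\bar X$. For nilpotent $\bar X$, we argue by downward induction on the dimension of the $\bar H$-orbit. Take $\lambda$ as in Lemma 4.1.1, and put $\Sigma=\bar X+\bigoplus_{j\le1}V_b(j)$. The pre-image of $\Sigma$ is a coset of $\mathfrak h_{y-\epsilon\lambda,b-\epsilon}$, which has mass zero because $D$ vanishes on $\mathfrak h_{t+}$. Thus $\sum_{\bar X_1\in\Sigma}\nu(\bar X_1)=0$.

Let $\mathfrak s$ be a complement to $[\bar X,\bar{\mathfrak h}]$ in $\bar{\mathfrak h}$ that is stable under $\Delta$ and $\lambda$. Its weights are non-positive. Working downwards through the weights, we may conjugate any $\bar X_1\in\Sigma$ into $\bar X+\mathfrak s$ by a rational point of the reductive quotient.

The action $z\mapsto z^2\lambda(z)^{-1}$ contracts $\bar X+\mathfrak s$ to $\bar X$ and preserves nilpotent orbits. By separability, $\bar X$ is an isolated point of the intersection of its orbit with $\bar X+\mathfrak s$, hence the only one. Every other nilpotent element of $\bar X+\mathfrak s$ therefore has a larger orbit. By induction, the sum above is a positive multiple of $\nu(\bar X)$. This proves the claim.

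By (B4), it follows that restriction $\mathcal E_{t-1}\to\mathcal E_t$ is injective for every $t$. Scaling by a uniformiser shows that the two spaces have the same dimension, so restriction is bijective. Thus each $D\in\mathcal E_t$ extends to an invariant $\hat\nu$ on all of $\mathfrak h$ whose non-degenerate components vanish. By (B5), $\nu$ is supported on the nilpotent cone. ∎

### 4.2. Semisimple descent

We return to the notation of §3.3, and fix $t>\operatorname{sd}(\gamma)$. For $u\in H_t$, the operator $\operatorname{Ad}(\gamma u)-1$ is invertible on $\mathfrak h^\perp$. Hence $(g,u)\mapsto g\gamma ug^{-1}$ is a submersion from $G\times H_t$ to $G$.

Pulling back the character $\Theta_\pi$ of an admissible representation, and composing with $\operatorname{Exp}$, gives an invariant generalised function $\Theta_{\pi,\gamma}$ on $\mathfrak h_t$. On regular elements, it is $Y\mapsto\Theta_\pi(\gamma\operatorname{Exp}Y)$. The next lemma is our version of [S1, Lemma 4.4.3].

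**Lemma 4.2.1.** *For $y\in\mathcal B(H)$, $a\ge t$, $X\in\mathfrak h_{y,-a}$, and $Y\in\mathfrak h_{y,t}$, we have*
$$(\Theta_{\pi,\gamma})_{y,a,X}(Y)=\operatorname{tr}\bigl(\pi(\gamma\operatorname{Exp}Y)\,e_{G_{y,a},\psi_X}\bigr).$$

*Proof.* Let $\delta\in\gamma H_{y,t}$, let $0\le i\le\operatorname{sd}(\gamma)$, and let $A\in(\mathfrak l^i\cap(\mathfrak l^{i+})^\perp)_{y,a-i}$. By Lemma 3.1.1 and (3.4), for $v\in\mathfrak m_{y,a}$, conjugation by $\operatorname{Exp}A$ sends $\delta\operatorname{Exp}(v)$ to
$$\delta\operatorname{Exp}\bigl(v+(\operatorname{Ad}(\gamma)^{-1}-1)A\bigr)\quad\text{modulo }M_{y,a+}.$$
As $i$ and $A$ vary, the increments generate $(\mathfrak m\cap\mathfrak h^\perp)_{y,a}$. Thus $\operatorname{tr}(\pi_N(\delta\operatorname{Exp}v)e_{M_{y,a+}})$ depends only on the $\mathfrak h$-component of $v$. By Lemma 3.3.1, we obtain
$$\operatorname{tr}(\pi(\delta)e_{G_{y,a},\psi_X})=\operatorname*{avg}_{h\in H_{y,a}}\psi_X(h)^{-1}\operatorname{tr}(\pi(\delta h)e_{G_{y,a+}}).$$
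Iterating this identity with $X=0$, we may replace $a+$ on the right by any larger $b$.

For large $b$, the inverse function theorem identifies $\gamma uG_{y,b}$, with its normalised measure, with the product of $uH_{y,b}$ and a small transversal to $H$. Hence $\operatorname{tr}(\pi(\gamma u)e_{G_{y,b}})$ is the average of $\Theta_{\pi,\gamma}$ over $\operatorname{Log}u+\mathfrak h_{y,b}$. ∎

At $\gamma=1$, the next theorem is the Hales–Moy–Prasad conjecture.

**Theorem 4.2.2.** *If $\pi$ is irreducible, and $t$ exceeds both $\operatorname{sd}(\gamma)$ and the depth of $\pi$, then*
$$\Theta_{\pi,\gamma}=\sum_{\mathcal O}c_{\mathcal O}(\pi,\gamma)\,\hat\mu_{\mathcal O}\quad\text{on }\mathfrak h_t,$$
*for some constants $c_{\mathcal O}(\pi,\gamma)$ indexed by the nilpotent $H$-orbits in $\mathfrak h$.*

*Proof.* For $a\ge t$, every $(G_{y,a},\psi_X)$ contained in $\pi$ is degenerate [MP]. By Lemma 4.2.1 and (B4), $\Theta_{\pi,\gamma}$ lies in $\mathcal E_t$. Now apply Proposition 4.1.3. ∎

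### 4.3. Induction of distributions

Let $Z$ be good of depth $-r$, and suppose that $0<t\le r$. For $g\in G$, put $Z_g=\operatorname{Ad}(g)Z$ and $H_g=H\cap gG'g^{-1}$. By Lemma 3.2.1(1), the set $\mathcal V=\mathfrak h\cap\mathcal U$ is the disjoint union of the sets
$$\operatorname{Ad}(H)\bigl(Z_g+(\mathfrak h_g)_{(-r)+}\bigr),\qquad g\in H\backslash G/G',\quad g^{-1}\gamma g\in G'.$$
The index set is finite, because $H$ has finitely many conjugacy classes of maximal tori.

We say that $D$ on $\mathfrak h_t$ is *carried by* $\mathcal V$ if $D=\hat\nu$ there, for some invariant $\nu$ supported in $\mathcal V$. By (B4), we may fix a positive $t_1<t$ with $\mathfrak h_{t_1}=\mathfrak h_t$.

**Lemma 4.3.1.** *Let $D$ be an invariant generalised function on $\mathfrak h_t$.*

1. *Suppose that $D_{y,r,X}=0$ for $X\notin\mathcal V$, and that the non-degenerate components $D_{y,a,X}$ with $a>r$ vanish. Then $D$ is carried by $\mathcal V$.*
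2. *Suppose that $D$ is carried by $\mathcal V$, and that $D_{y,r,Z_g}$ vanishes on $\mathfrak h_{y,t_1}$ for all $g$ as above and all $y\in\mathcal B(H_g)$. Then $D=0$.*

*Proof.* For (1), write $D=\hat\nu$, and apply Proposition 4.1.2 to $D-\widehat{1_{\mathcal V}\nu}$.

For (2), the same proposition reduces us to showing that $D_{y,r,X}=0$ for $X\in Z_g+(\mathfrak h_g)_{(-r)+}$. By Lemma 3.2.1(2), $y$ lies in $\mathcal B(H_g)$. By (B5), there is a nearby $y_1\in\mathcal B(H_g)$ such that $\mathfrak h_{y,t}\subseteq\mathfrak h_{y_1,t_1}$, and $\psi_X=\psi_{Z_g}$ on $\mathfrak h_{y_1,r}\subseteq\mathfrak h_{y,r}$. Then $D_{y,r,X}$ is a component of $D_{y_1,r,Z_g}=0$. ∎

Lemmas 3.2.2, 4.2.1, and 4.3.1(1) give our existence result.

**Corollary 4.3.2.** *If $\pi$ is irreducible and contains $(G_{x,r},\psi_Z)$, and $\operatorname{sd}(\gamma)<t\le r$, then $\Theta_{\pi,\gamma}$ is carried by $\mathcal V$.*

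Now suppose that $\gamma\in G'$, and give $H/H'\cong\operatorname{Ad}(H)Z$ its Liouville measure. For an $H'$-invariant distribution $\nu'$ supported in $Z+\mathfrak h'_{(-r)+}$, define
$$(\operatorname{Ind}\nu')(f)=\int_{H/H'}\nu'(f\circ\operatorname{Ad}h)\,dh.$$
The integrand has compact support, by the discussion following Lemma 3.2.1. That lemma also gives, for $y\in\mathcal B(H')$,
$$(\widehat{\operatorname{Ind}\nu'})_{y,r,Z}(Y)=\int_{H_{y,0+}/H'_{y,0+}}(\hat\nu')_{y,r,Z}\bigl(\operatorname{pr}\operatorname{Ad}(k^{-1})Y\bigr)\,dk.\tag{4.1}$$
By (4.1) and Lemma 4.3.1(2), the restriction of $\widehat{\operatorname{Ind}\nu'}$ to $\mathfrak h_t$ depends only on the restriction $D'$ of $\hat\nu'$ to $\mathfrak h'_t$. We denote it by $\operatorname{Ind}_{H'}^HD'$.

For $X\in Z+\mathfrak h'_{(-r)+}$, the determinants of $\operatorname{ad}X$ and $\operatorname{ad}Z$ on $W_H$ have the same absolute value. Writing $\mu^H_X$ for the Liouville measure on the $H$-orbit of $X$, we therefore have
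$$\operatorname{Ind}_{H'}^H\hat\mu^{H'}_X=\hat\mu^H_X.\tag{4.2}$$

## 5. Computation of asymptotic expansions

### 5.1. The Weil representation

Give $W$ the symplectic form $\langle v,w\rangle=B(Z,[v,w])$. For $x\in\mathcal B(G')$, the lattices $W_{x,s}$ and $W_{x,s+}$ are dual. Let $(\rho,\mathcal S)$ be the smooth Heisenberg representation, so that $\rho(v)\rho(w)=\psi(\frac12\langle v,w\rangle)\rho(v+w)$. Let $P_x$ be the projection onto the space $\mathcal S_x$ of $W_{x,s+}$-fixed vectors. We abbreviate $\operatorname{Ad}(g)w$ to $gw$.

**Lemma 5.1.1.** *There is a smooth action $\omega$ of $G'$ on $\mathcal S$ such that $\omega(g)\rho(w)\omega(g)^{-1}=\rho(gw)$, and such that each $G'_{x,0+}$ acts trivially on $\mathcal S_x$.*

*Proof.* Decompose $W$ under $\mathsf Z(G')^\circ$. Asymmetric Galois orbits of weights give polarised spaces, and symmetric orbits give skew-Hermitian spaces. Thus $G'$ acts through a product of general linear and unitary groups. The metaplectic $\mathbb C^\times$-extension splits over these ([MVW, Chapter 3], [Ku]), which gives a unitary action $\omega_1$.

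Write $\omega_1(g)=z(g)\tilde g$ with $\tilde g$ in the metaplectic double cover. Then $z^2$ is a character of $G'$. The pro-$p$ group $G'_{x,0+}$ lifts uniquely to the double cover. By Schur's lemma, the lift acts on $\mathcal S_x$ by a character.

That character is trivial. Indeed, the group preserves any self-dual lattice between $W_{x,s+}$ and $W_{x,s}$, and the lattice model gives a lift that fixes the corresponding vector [MVW, Chapter 2].

Choose $n$ so that $(z^2)^{p^n}$ is trivial on every $G'_{x,0+}$. Then $\omega=(z^2)^{-(p^n+1)/2}\,\omega_1$ has the required properties. ∎

Fix $\omega$. For semisimple $g\in G'$, put $W_g=(g-1)W$, and define $Q_g(w)=\frac12\langle(1-g^{-1})^{-1}w,w\rangle$ on $W_g$. Equivalently, $Q_g((1-g^{-1})v)=\frac12\langle v,gv\rangle$.

**Lemma 5.1.2** (compare [Ho])**.** *There is a unique number $\tau(g)$ such that, for all $f\in C_c^\infty(W)$,*
$$\operatorname{tr}\Bigl(\omega(g)\int_Wf(w)\rho(w)\,dw\Bigr)=\tau(g)\int_{W_g}f(w)\,\psi(Q_g(w))\,dw.$$

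*Proof.* The generalised function $\operatorname{tr}(\omega(g)\rho(w))$ is unchanged when $\rho(w)$ is replaced by $\rho(-g^{-1}v)\rho(w)\rho(v)$. Taking $v$ fixed by $g$ shows that it is supported on $W_g$. Taking $v\in W_g$ shows that it is a multiple of $\psi\circ Q_g$ there. ∎

The class function $\tau$ is known explicitly. Its absolute value is $|\det(g-1\mid W_g)|^{-1/2}$, and its phase is expressed through Weil indices and the chosen splitting [Ho, Th]. We shall use only Lemma 5.1.2.

### 5.2. Matching representations

By Lemma 3.1.1(2), the formula
$$\rho_x(j)=\psi_Z(\operatorname{Log}j)\,\rho\bigl((\operatorname{Log}j)^W\bigr)$$
defines a representation of $J_x$ on $\mathcal S_x$. It is the unique irreducible one on which $e_x$ is non-zero. For a smooth representation $(\pi,V)$ of $G$, we therefore have
$$e_xV=V_x\otimes\mathcal S_x,\qquad V_x=\operatorname{Hom}_{J_x}(\mathcal S_x,V).$$
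An element $g\in G'$ maps $V_x$ to $V_{gx}$ by $f\mapsto\pi(g)f\omega(g)^{-1}$. The group $G'_{x,r}$ acts on $V_x$ by $\phi$.

Proposition 5.2.1 plays, for all representations, the role that [S1, Theorem 5.3.8] plays for supercuspidal ones.

**Proposition 5.2.1.** *Suppose that $\pi$ is irreducible and contains $(G_{x,r},\psi_Z)$ for some $x\in\mathcal B(G')$. There is an irreducible representation $(\pi',V')$ of $G'$ with $G'$-equivariant identifications $e'_yV'=V_y$ for all $y\in\mathcal B(G')$. The twist $\pi'\otimes\phi^{-1}$ has depth less than $r$. For $g\in G'$ and $j\in J_y$, we have*
$$\operatorname{tr}(\pi(gj)e_y)=\operatorname{tr}(\pi'(g)e'_y)\,\operatorname{tr}(\omega(g)\rho_y(j)P_y).\tag{5.1}$$

*Proof.* **Transition maps.** The space $\operatorname{Hom}(\mathcal S_y,\mathcal S_x)$ is spanned by the operators $P_x\rho(w)P_y$. Conjugation by $v\in W_{x,s}\cap W_{y,s}$ multiplies such an operator by $\psi(\langle v,w\rangle)$. The invariants are therefore spanned by those with $w\in W_{x,s+}+W_{y,s+}$, and these are multiples of $P_xP_y$. This operator is non-zero, since its trace is positive.

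The map $e_x:e_yV\to e_xV$ commutes with $J_x\cap J_y$. It therefore equals $t_{xy}\otimes P_x$ for a unique map $t_{xy}:V_y\to V_x$. These maps are compatible with the action of $G'$, and $t_{xx}=1$.

**Nearby points.** Write $x\succeq y$ if $\mathfrak g'_{x,r}\subseteq\mathfrak g'_{y,r}$, $W_{y,s+}\subseteq W_{x,s+}$, and $G'_{y,r}\subseteq G'_{x,0+}$. This holds for all $x$ near $y$.

In this case $J_x\subseteq J_y$ and $\mathcal S_x\subseteq\mathcal S_y$, and $t_{xy}$ is restriction. Moreover, $e_xe_y=e'_ye_x$. The images of the two sides are $V_y\otimes\mathcal S_x$ and $e'_yV_x\otimes\mathcal S_x$. Hence $t_{xy}$ identifies $V_y$ with $e'_yV_x$.

For $f\in V_y$ and $\xi\in\mathcal S_x$, apply $e_z$ to the equality $f(\xi)=(t_{xy}f)(\xi)$. Since $P_zP_x\ne0$, we obtain
$$t_{zx}t_{xy}=t_{zy}\qquad\text{for all }z,\text{ whenever }x\succeq y.\tag{5.2}$$

**Construction of $\pi'$.** Let $V'$ be the quotient of $\bigoplus_xV_x$ by the relations $f=t_{xy}f$ for $x\succeq y$. It is a smooth representation of $G'$. By (5.2), the maps $t_{zy}$ define a retraction $p_z:V'\to V_z$. Thus $V_z$ embeds in $V'$. Since $p_z$ is $G'_{z,r}$-equivariant, we have $p_z=p_ze'_z$.

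We claim that $e'_zV_y\subseteq V_z$. Subdivide the segment from $y$ to $z$ by points $y=z_0,\dots,z_n=z$, with consecutive points comparable under $\succeq$. Iwahori factorisation along the segment gives $e'_{z_{k+1}}e'_{z_k}e'_y=e'_{z_{k+1}}e'_y$. By the discussion of nearby points, $e'_{z_{k+1}}V_{z_k}\subseteq V_{z_{k+1}}$. The claim follows by induction.

Hence $e'_zV'=V_z$, and $e'_z$ acts on $V_y$ as $t_{zy}$. For $g\in G'$, we now have
$$e_z\pi(g)e_y=e'_z\pi'(g)e'_y\otimes P_z\omega(g)P_y,\tag{5.3}$$
which gives (5.1).

**Irreducibility.** The space $V'$ is non-zero by (3.1). Since $\pi'\otimes\phi^{-1}$ is generated by its $G'_{x,r}$-fixed vectors, as $x$ varies, all its irreducible subquotients have depth less than $r$. Thus a non-zero subrepresentation $U\subseteq V'$ has $e'_xU\ne0$ for some $x$.

The subspace $e'_xU\otimes\mathcal S_x$ generates $V$. By (3.2) and (5.3), it follows that $e_yV\subseteq e'_yU\otimes\mathcal S_y$ for all $y$. Hence $U=V'$. ∎

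**Remark 5.2.2.** Let $\pi$ be a Yu supercuspidal, induced from $\sigma\otimes\mathcal S_o$ on $G'_oJ_o$, where $G'_o$ is the stabiliser of $o$ in the reduced building. Then $\pi'$ contains $\sigma$, and so is its irreducible compact induction. The action of $G'_o$ on $\mathcal S_o$ used in [S1] differs from ours by a character that is trivial on $G'_{o,0+}$. Up to that normalisation, $\pi'$ is the representation considered there.

### 5.3. Gauss sums

Fix $y\in\mathcal B(T)$, where $T$ is a maximal torus of $G'$, and a full-rank subgroup $L\supseteq T$. The image of $L_{y,a}$ in $L/L'$ has Liouville measure $\operatorname{vol}((W_L)_{y,a})$.

Let $\chi$ be a class function on $L'_{y,0+}$ with $\chi(uh)=\chi(u)\phi(h)$ for $h\in L'_{y,r}$. For $\delta\in L_{y,0+}$, put
$$Y_k=\operatorname{Ad}(k^{-1})\operatorname{Log}\delta,\qquad f(k)=\chi(\operatorname{Exp}\operatorname{pr}Y_k),\qquad R_L\chi(\delta)=\int_{L_{y,0+}/L'_{y,0+}}f(k)\,dk.$$
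Write $c(k)$ for the depth of $Y_k^W$ at $y$.

**Lemma 5.3.1.** *Suppose that $\operatorname{Log}\delta\in\mathfrak z(\mathfrak l)+\mathfrak l_{y,i}$ with $0<i<r$. If $c<(r+i)/2$, then the shell $c(k)=c$ contributes nothing to $R_L\chi(\delta)$.*

*Proof.* Put $a=r-c$, so that $a+i>c$ and $2a+i>r$. For $A\in\mathfrak l_{y,a}$, we have $Y_{k\operatorname{Exp}A}=Y_k-[A,Y_k]+O(r+)$. Thus the shell is a union of cosets of $L_{y,a}$.

The $\mathfrak l'$-component of $A$ only conjugates $\operatorname{pr}Y_k$, modulo depth $r+$. Hence $f(k\operatorname{Exp}A)=f(k)\,\psi(-\langle A^W,Y_k^W\rangle)$. The last factor is a non-trivial character of $A$. ∎

Every element of $L_{y,0+}$ is uniquely of the form $u\operatorname{Exp}w$, with $u\in L'_{y,0+}$ and $w\in(W_L)_{y,0+}$. Define $\dot\chi(u\operatorname{Exp}w)$ to be $\chi(u)$ if $w\in W_{y,s+}$, and $0$ otherwise.

Lemma 5.3.1, with $i$ small, removes the shells with $c\le s$. On the other shells, Lemma 3.1.1(2, 4) gives $f(k)=\dot\chi(k^{-1}\delta k)$. Hence
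$$R_L\chi(\delta)=\int_{L_{y,0+}/L'_{y,0+}}\dot\chi(k^{-1}\delta k)\,dk.\tag{5.4}$$

For the rest of this subsection, suppose that $\gamma\in G'$, that $\operatorname{sd}(\gamma)<t\le r$, and that $y\in\mathcal B(H')$. We take $T\subseteq H'$. Put $W^i=W\cap\mathfrak l^i\cap(\mathfrak l^{i+})^\perp$. For $0<i\le\operatorname{sd}(\gamma)$, define the Gauss sum
$$\mathfrak G_i=\int_{W^i_{y,(r-i)/2}}\psi\bigl(-\tfrac12\langle v,\gamma v\rangle\bigr)\,dv.$$

**Lemma 5.3.2.** *For such $i$, and for $\delta\in\gamma_+H_{y,t}$, we have $R_{L^i}\chi(\delta)=\mathfrak G_i\,R_{L^{i+}}\chi(\delta)$.*

*Proof.* Put $L=L^i$, $m=(r-i)/2$, $K_+=L^{i+}_{y,0+}$, and $K'=L'_{y,0+}$. By (3.4), modulo $\mathfrak z(\mathfrak l)$, we have $Y_k=\Lambda+O(i+)$, where $\Lambda=\operatorname{Log}\gamma_i$. On $\mathfrak l$, the operator $\operatorname{ad}\Lambda$ agrees with $\operatorname{Ad}(\gamma)-1$ up to an operator that raises depth by more than $i$.

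By Lemma 5.3.1, we may restrict both integrals to the set where $c(k)\ge i+m$. This condition is stable under right translation by $L_{y,m}$.

We claim that it implies $k\in K_+L_{y,m}K'$. Suppose that $k\in K_+L_{y,b}K'$ with $0<b<m$. Modulo $L_{y,b+}K'$, write $k=k_1\operatorname{Exp}A$ with $k_1\in K_+$ and $A\in W^i_{y,b}$. The $W^i$-component of $Y_{k_1\operatorname{Exp}A}$ is $-[A,\Lambda]+O((b+i)+)$. This forces $A\in W^i_{y,b+}$, and the claim follows by induction on $b$.

Now let $k\in K_+$ satisfy $c(k)\ge i+m$, and let $A\in(W_L)_{y,m}$. Then $\operatorname{pr}(Y_{k\operatorname{Exp}A}-Y_k)$ has depth at least $r$, and
$$f(k\operatorname{Exp}A)=f(k)\,\psi\bigl(-\langle A,Y_k^W\rangle+\tfrac12\langle A,[A,\Lambda]\rangle\bigr).$$
The linear term comes from $Y_k-\Lambda$, by Lemma 3.1.1(3). For the quadratic term, write $\operatorname{Exp}(A)^{-1}$ as a product of torus and root elements. Modulo depth $r+$, the $\mathfrak t$-component of $(\operatorname{Ad}(\operatorname{Exp}A)^{-1}-1)\Lambda$ then has one term $[A_\alpha,[A_{-\alpha},\Lambda]]$ for each pair $\pm\alpha$. This term is symmetric in $\pm\alpha$, so the sum is half the $\mathfrak t$-component of $[A,[A,\Lambda]]$.

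Write $A=A_1+A_2$ with $A_1\in W_{L^{i+}}$ and $A_2\in W^i$. The formula becomes
$$f(k\operatorname{Exp}A)=f(k\operatorname{Exp}A_1)\,\psi\bigl(-\tfrac12\langle A_2,\gamma A_2\rangle\bigr).$$
The measure of $K_+L_{y,m}K'/K'$ is $\operatorname{vol}(W^i_{y,m})$ times that of $K_+/(K_+\cap K')$. Averaging over $k$ and $A$ gives the result. ∎

The Weil character absorbs these Gauss sums.

**Lemma 5.3.3.** *We have $\tau(\gamma_0)\prod_{i>0}\mathfrak G_i=\tau(\gamma)$.*

*Proof.* Since $\gamma_+$ acts trivially on $\mathcal S_y$, we have $\operatorname{tr}(\omega(\gamma_0)P_y)=\operatorname{tr}(\omega(\gamma)P_y)$. We compute both sides by Lemma 5.1.2.

The space $W_\gamma$ is the orthogonal sum of $W_{\gamma_0}$ and the $W^i$ with $i>0$. On $W_{\gamma_0}$, the operators $(1-\gamma_0^{-1})^{-1}$ and $(1-\gamma^{-1})^{-1}$ have integral eigenvalues. Hence $Q_{\gamma_0}$ and $Q_\gamma$ map $(W_{\gamma_0})_{y,s+}$ into $\mathfrak p$. We obtain $\tau(\gamma_0)=\tau(\gamma)\prod_iI_i$, where
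$$I_i=\int_{W^i_{y,s+}}\psi(Q_\gamma(w))\,dw=d_i\int_{W^i_{y,(s-i)+}}\psi\bigl(\tfrac12\langle v,\gamma v\rangle\bigr)\,dv$$
and $d_i=|\det(1-\gamma^{-1}\mid W^i)|$.

Put $m=(r-i)/2$. The last quadratic form has polar form $\frac12\langle v,(\gamma-\gamma^{-1})v'\rangle$, for which $W^i_{y,m}$ and $W^i_{y,m+}$ are dual. The integral therefore reduces to one over $W^i_{y,m}$, and $I_i=d_i\overline{\mathfrak G_i}$. Also,
$$|\mathfrak G_i|^2=\operatorname{vol}(W^i_{y,m})\operatorname{vol}(W^i_{y,m+})=\frac{\operatorname{vol}(W^i_{y,m})}{\operatorname{vol}(W^i_{y,m+i})}=d_i^{-1}.$$
Hence $I_i\mathfrak G_i=1$. ∎

We can now compute the components that Lemma 4.3.1(2) requires.

**Proposition 5.3.4.** *Let $\pi$ and $\pi'$ be as in Proposition 5.2.1, and put $\chi_\gamma(u')=\operatorname{tr}(\pi'(\gamma u')e'_y)$ for $u'\in H'_{y,0+}$. Then, for $u\in H_{y,t}$,*
$$\operatorname{tr}\bigl(\pi(\gamma u)\,e_{G_{y,r},\psi_Z}\bigr)=\tau(\gamma)\,R_H\chi_\gamma(u).$$

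*Proof.* Put $L=L^{0+}$ and $\delta=\gamma_+u$. Define $\chi(u')=\operatorname{tr}(\pi'(\gamma_0u')e'_y)$ on $L'_{y,0+}$. Put $K=M'_{y,0+}M_{y,s}$, and let $e^M_y$ be the analogue of $e_y$ for $M$. By Lemma 3.3.1, and (3.1) for $M$, the left-hand side is
$$\sum_{k\in M_{y,0+}/K}\Xi(k^{-1}\gamma_0\delta k),\qquad\text{where }\Xi(m)=\operatorname{tr}(\pi_N(m)e^M_y).$$
By the orthogonality in (3.1), the restriction of $\Xi$ to $\gamma_0M_{y,0+}$ is supported on $\gamma_0K$. On that coset, Lemma 3.3.1 gives $\Xi(m)=\operatorname{tr}(\pi(m)e_y)$.

Only $k\in L_{y,0+}K$ contribute. Indeed, suppose that $k\in k_1\operatorname{Exp}(A)M_{y,b+}K$, with $k_1\in L_{y,0+}$, $A\in W^0_{y,b}$, and $0<b<s$. Discarding the factor in $K$, we find that the $W^0$-component of $\operatorname{Log}(\gamma_0^{-1}k^{-1}\gamma_0\delta k)$ is $(1-\gamma_0^{-1})A+O(b+)$. If $k$ contributes, then this has depth at least $s$, so $A\in W^0_{y,b+}$. We conclude by induction on $b$.

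For $u'\in L'_{y,0+}$ and $w\in(W_L)_{y,s}$, equation (5.1) gives
$$\Xi(\gamma_0u'\operatorname{Exp}w)=\chi(u')\operatorname{tr}(\omega(\gamma_0)\rho(w)P_y).$$
We have $W=W_L\oplus W_{\gamma_0}$. By Lemma 5.1.2, the last trace vanishes unless $w\in W_{y,s+}$. In that case, it equals $\tau(\gamma_0)\operatorname{vol}((W_L)_{y,s+})^{-1}=\tau(\gamma_0)\operatorname{vol}((W_L)_{y,s})$.

This volume is the measure of each coset in the sum. By (5.4), the left-hand side of the proposition is therefore $\tau(\gamma_0)R_L\chi(\delta)$. By Lemmas 5.3.2 and 5.3.3, this equals $\tau(\gamma)R_H\chi(\gamma_+u)$. Finally, $\gamma_+$ is central in $H$, so (5.4) gives $R_H\chi(\gamma_+u)=R_H\chi_\gamma(u)$. ∎

### 5.4. Characters

The only assumption in force is Hypothesis 2.1.1. Given an irreducible representation $\pi$ of depth $r>0$, Lemma 3.2.2 provides $Z$ and $G'$, Lemma 5.1.2 provides $\tau$, and Proposition 5.2.1 provides $\pi'$. We write $\gamma^g=g^{-1}\gamma g$.

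**Theorem 5.4.1.** *Let $\gamma\in G$ be semisimple, put $H=C_G(\gamma)^\circ$, and suppose that $\operatorname{sd}(\gamma)<t\le r$. Then, on $\mathfrak h_t$,*
$$\Theta_{\pi,\gamma}=\sum_{\substack{g\in H\backslash G/G'\\ \gamma^g\in G'}}\tau(\gamma^g)\,\operatorname{Ind}_{H_g}^H\Theta_{{}^g\pi',\gamma}.$$

*Proof.* By Corollary 4.3.2 for $gG'g^{-1}$, each summand is defined. By the same corollary for $G$, both sides are carried by $\mathcal V$. Choose $t_1>\operatorname{sd}(\gamma)$ as in §4.3. By Lemma 4.3.1(2), it suffices to compare the components at $(y,r,Z_g)$ on $\mathfrak h_{y,t_1}$. Only the $g$th summand contributes to these, and by transport of structure we may take $g=1$.

By Lemma 4.2.1, the component of the left-hand side at $Y=\operatorname{Log}u$ is $\operatorname{tr}(\pi(\gamma u)e_{G_{y,r},\psi_Z})$. By (4.1), and Lemma 4.2.1 for $G'$, that of the right-hand side is $\tau(\gamma)R_H\chi_\gamma(u)$. They agree by Proposition 5.3.4. ∎

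By (4.2), any expansion of the $\Theta_{{}^g\pi',\gamma}$ over orbits in $Z_g+(\mathfrak h_g)_{(-r)+}$ transfers to $\pi$, with its coefficients multiplied by $\tau(\gamma^g)$. For supercuspidal $\pi$, compact $\gamma$, and $t=r$, this is the recipe of [S1, Theorem 5.3.11] in our normalisations. Such expansions always exist at $t=r$.

**Corollary 5.4.2.** *Write $\pi'=\pi^\flat\otimes\phi$, and suppose that $\operatorname{sd}(\gamma)<r$. Then, on $\mathfrak h_r$,*
$$\Theta_{\pi,\gamma}=\sum_g\tau(\gamma^g)\,\phi(\gamma^g)\sum_{\mathcal O}c_{\mathcal O}({}^g\pi^\flat,\gamma)\,\hat\mu^H_{Z_g+\mathcal O},$$
*where $\mathcal O$ runs over the nilpotent orbits of $H_g$. In particular, if $\gamma$ is regular, then*
$$\Theta_\pi(\gamma)=\sum_g\tau(\gamma^g)\,\Theta_{\pi'}(\gamma^g).$$

*Proof.* Apply Theorem 4.2.2 to $\pi^\flat$, which has depth less than $r$. Since $\phi\circ\operatorname{Exp}=\psi_Z$ on $\mathfrak g'_r$, the first formula follows from Theorem 5.4.1 and (4.2). If $\gamma$ is regular, then $H=H_g$ is a torus, and $\operatorname{Ind}$ is the identity. ∎

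We now iterate, replacing $\pi$ by $\pi^\flat$. The depths decrease within a discrete set, so the process stops. It yields twisted Levi subgroups $G=G^d\supseteq\dots\supseteq G^0$ and representations $\pi_j$ of $G^j$, with $\pi_d=\pi$ and $\pi_0$ of depth zero.

For $j\ge1$, the representation $\pi_j$ has depth $r_j$, where $0<r_1<\dots<r_d$. It comes with data $Z_j$, $\phi_j$, and $\tau_j$ such that $\pi_j'=\pi_{j-1}\otimes\phi_j$. Put $\theta=\prod_j\phi_j$ and $\boldsymbol\tau=\prod_j\tau_j$ on $G^0$.

Let $\gamma\in G^0$ be semisimple, put $H^j=H\cap G^j$, and let $\mathcal O$ be a nilpotent orbit of $H^0$. We define *Green functions* on $\mathfrak h^j_{0+}$ by
$$\mathcal Q^0=\hat\mu_{\mathcal O},\qquad\mathcal Q^j=\operatorname{Ind}_{H^{j-1}}^{H^j}\bigl((\phi_j\circ\operatorname{Exp})\,\mathcal Q^{j-1}\bigr),\qquad\mathcal Q_{\gamma,\mathcal O}=\mathcal Q^d.$$
To see that this makes sense, note that $\mathcal Q^{j-1}$ is the Fourier transform of a distribution supported in $\mathfrak h^{j-1}_{(-r_j)+}$. For $a\ge r_j$, the $(y,a,X)$-component of the product is $\phi_j\circ\operatorname{Exp}$ times the $(y,a,X-Z_j)$-component of $\mathcal Q^{j-1}$. Hence Lemma 4.3.1(1) applies.

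The Green function depends only on $\mathcal O$, the groups $H^j$, and the pairs $(Z_j,\phi_j)$. It does not depend on $\pi_0$.

**Theorem 5.4.3.** *Let $\gamma\in G$ be semisimple, and suppose that $\operatorname{sd}(\gamma)<t\le r_1$. Then, for $Y\in\mathfrak h_t$,*
$$\Theta_{\pi,\gamma}(Y)=\sum_{\substack{g\in H\backslash G/G^0\\ \gamma^g\in G^0}}\boldsymbol\tau(\gamma^g)\,\theta(\gamma^g)\sum_{\mathcal O}c_{\mathcal O}(\pi_0,\gamma^g)\,\mathcal Q_{\gamma^g,\mathcal O}(\operatorname{Ad}(g^{-1})Y),$$
*as generalised functions. Every regular semisimple element of $G$ has the form $\gamma\operatorname{Exp}Y$ for some such $\gamma$, $t$, and $Y$.*

*If $\phi_j\circ\operatorname{Exp}=\psi_{Z_j}$ on $\mathfrak g^{j-1}_t$ for all $j$, then, at depth $t$, the Green function is the Fourier transform of the orbital integral through $Z_1+\dots+Z_d+\mathcal O$.*

*Proof.* We argue by induction on $d$, the depth-zero case being Theorem 4.2.2. Apply Theorem 5.4.1 to $\pi_d$. For $\gamma\in G^{d-1}$, we have
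$$\Theta_{\pi'_d,\gamma}=\phi_d(\gamma)\,(\phi_d\circ\operatorname{Exp})\,\Theta_{\pi_{d-1},\gamma},$$
into which we substitute the formula for $\pi_{d-1}$. The fibre of $H\backslash G/G^0\to H\backslash G/G^{d-1}$ over $g$ is $C_{G^{d-1}}(\gamma^g)^\circ\backslash G^{d-1}/G^0$. The two sums therefore combine into the stated one.

The second assertion follows from the factorisation (3.3) of a regular semisimple element, with $t$ small. For the last, multiplication by $\psi_{Z_j}$ translates orbits by $Z_j$, and (4.2) applies. ∎

When $F$ has characteristic zero and $p$ is large relative to the root datum and $\operatorname{ord}(p)$, we may take $\operatorname{Exp}$ to be the true exponential map. The characters $\phi_j$ can then be chosen to satisfy the last condition for every $t>0$. In that case, Theorem 5.4.3 extends the Kirillov-type formula of [FKS, Theorem 4.3.5] to all irreducible representations.
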